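\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}

\newcommand{\D}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ngl}{\mathrm{neg}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Non-existence of the vanishing viscosity limit]{Non-existence of the vanishing viscosity limit for the Navier-Stokes equations with the Neumann boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that solutions of the unforced Navier-Stokes equations with fixed initial data may have no limit as the viscosity tends to zero, even though they are unique and smooth. In an infinite cylinder this happens, on every time interval, for a dense set of axisymmetric data with vorticity in $L^q$, however large $q<\infty$ is. The same is true for planar flows.
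\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the limit $\nu\to0$ in the Neumann problem
\begin{equation*}
\begin{aligned}
\partial_t u-\nu\Delta u+u\cdot\nabla u+\nabla p=0,\quad \D u&=0 &&\textrm{in}\ \Pi\times(0,\infty),\\
(\nabla\times u)\times n=0,\quad u\cdot n&=0 &&\textrm{on}\ \partial\Pi\times(0,\infty),\\
u&=u_0 &&\textrm{on}\ \Pi\times\{t=0\},
\end{aligned}
\tag{1.1}
\end{equation*}
where $\Pi=\{r<1\}\subset\R^3$ in cylindrical coordinates $(r,\theta,z)$. Abe \cite{A1} developed the $L^p$-theory of (1.1) and used it in \cite{A2} to construct Euler flows by a vanishing viscosity method.

For $q\in[4,\infty]$, let $\mathcal X_q$ be the Banach space of axisymmetric vector fields without swirl $u_0\in L^2_\sigma\cap L^6_\sigma$ whose vorticity $\omega_0^\theta e_\theta$ satisfies $\omega^\theta_0/r\in L^2\cap L^q$. For $u_0\in\mathcal X_q$, the problem (1.1) has a unique global solution $u_\nu$, which is smooth for $t>0$ \cite[Theorem 1.1]{A2}. If $q=\infty$, the whole family $u_\nu$ converges to an Euler flow \cite[Theorem 1.3]{A2}. If $q<\infty$, compactness gives convergent subsequences. Our main result says that the passage to a subsequence cannot be avoided.

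\begin{thm}
There exist a sequence $\nu_N\to0$ and a vector field $u_*\in\bigcap_{4\le q<\infty}\mathcal X_q$, compactly supported in $\Pi$ and smooth outside one circle, with the following properties.

\noindent (i) Let $u_0\in u_*+\mathcal X_\infty$. Then there is no $T>0$ for which the solutions $u_{\nu_N}$ of (1.1) converge in the sense of distributions in $\Pi\times(0,T)$.

\noindent (ii) For each $q\in[4,\infty)$, the conclusion of (i) holds for a dense set of $u_0\in\mathcal X_q$.

\noindent (iii) For the data in (i) and (ii), two subsequences of $u_{\nu_N}$ converge locally uniformly to two weak solutions of the Euler equations which differ on every interval $(0,T)$. Both belong to $L^\infty(0,\infty;W^{1,q})$ if $u_0\in\mathcal X_q$, $q<\infty$.
\end{thm}

The corresponding question for planar flows is older. Vanishing viscosity limits with $L^q$-vorticity were constructed along subsequences in \cite{Bardos}, \cite{MY} under the Neumann boundary condition, and in \cite{DM} in the plane. For bounded vorticity the limit is unique by the theorem of Yudovich \cite{Yu}.

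\begin{thm}
Let $G$ be $\R^2$, $\mathbb T^2$, or a smoothly bounded and simply-connected planar domain with the boundary condition $u\cdot n=\curl u=0$. There exists $\omega_{*}\in\bigcap_{1\le q<\infty}L^q(G)$ such that, for every initial vorticity in $\omega_{*}+L^1\cap L^\infty$, the Navier-Stokes flows with viscosity $\nu_N$ do not converge in the sense of distributions in $G\times(0,T)$ for any $T>0$. Such initial vorticities are dense in $L^1\cap L^q$ for every $q<\infty$. (On $\mathbb T^2$ all vorticities have mean zero.)
\end{thm}

Thus viscosity does not select a solution of the Euler equations. Both theorems follow from a local statement, in which the boundary plays no role.

\begin{thm}
There exist a sequence $\nu_N\to0$ and a compactly supported solenoidal field $v_*\in\bigcap_{q<\infty}W^{1,q}(\R^2)$, smooth outside the origin, with the following property. Let $B$ be a disk centered at the origin and $T>0$. Let $v_N$ be vector fields such that $\omega_N=\curl v_N$ is a weak solution of
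\begin{equation*}
\begin{aligned}
\partial_t\omega_N+\D(v_N\omega_N)-\nu_N\Delta\omega_N&=h_N&&\textrm{in}\ B\times(0,T),\\
\omega_N&=\curl v_*+k_N&&\textrm{on}\ B\times\{t=0\}.
\end{aligned}
\tag{1.2}
\end{equation*}
Assume that the sequences $v_N$, $\D v_N$, $h_N$, $k_N$ are bounded in $L^\infty$ and that $\omega_N$ is bounded in $L^\infty(0,T;L^4(B))$. Then no subsequence of $v_N$ with infinitely many even and infinitely many odd indices converges in the sense of distributions in $B\times(0,T)$.
\end{thm}

Non-uniqueness for the planar Euler equations with $L^q$-vorticity was proved by Vishik \cite{Vishik} in the presence of a force; see also \cite{CFMS}. Albritton, Colombo and Mescolini \cite{ACM} obtained non-unique vanishing viscosity limits in this setting, with a force and with initial data depending on $\nu$. Without a force, Bru\`e, Colombo and Kumar \cite{BCK} proved non-uniqueness for a dense set of data when $q$ is close to one. Their solutions are not vanishing viscosity limits. In the opposite direction, Galeati \cite{Gal} showed that the planar limit exists for a residual set of data in $L^2$.

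Very recently, Choi \cite{Choi}, Coiculescu \cite{Coi} and Hou, Qin, Song and Zhang \cite{H1}, \cite{H2} constructed particular planar data with unbounded vorticity in every $L^q$, $q<\infty$, for which the unforced Euler equations have two solutions. The paper \cite{H2} also cites a work entitled \textit{Non-unique vanishing-viscosity solutions of 2D Euler with vorticity in $L^p$}. We have not seen that work, and we claim no priority for the existence of two planar vanishing viscosity solutions as such. The point of Theorems 1.1--1.3 is that the viscosity alone decides between the limits, for one and the same datum, and that no bounded perturbation of the vorticity restores convergence. This stability is the source of the density statements and of the three-dimensional result.

Let us describe the proof of Theorem 1.3. The field $v_*$ is an infinite array of steady vortices with zero circulation. Arrays of neutral vortices, perturbed at the finest scale, are used in \cite{H1}. The idea that an error can travel from infinitely small scales to a finite scale in finite time goes back to Lorenz \cite{Lorenz}; see \cite{Pal} for a dyadic model. For passive scalars, a lack of selection by vanishing diffusivity is proved in \cite{CCS}.

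Our $n$-th vortex has size $1/n!$ and vorticity of order $a^n$, where $a>1$. It consists of three circular flows, arranged so that its dominant unstable eigenvalue is real and simple. A growing perturbation therefore has a \textit{sign}. At viscosity $\nu_N$ the three parts of the $N$-th vortex diffuse into each other and create a quadrupole moment. This excites the unstable mode of vortex $N-1$, which in turn excites vortex $N-2$, and so on. We place the vortices so that the sign is reversed at each step. The sign which arrives at a fixed vortex is then determined by the parity of $N$.

The main difficulty is that we know almost nothing about a vortex after it has left the linear regime, so that it might later cancel its own signal. We take $a$ close to one, which makes consecutive growth rates nearly resonant. The linear phase then contributes a multiple of $1/(a-1)$ to the next unstable mode, whereas everything that happens afterwards contributes $O(1)$. The signal reaches vortex $n$ in $O(\log n)$ of its turnover times. A bounded perturbation has exponentially small relative size there and is amplified only by a power of $n$, so it cannot change the sign.

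Section 2 contains the construction of the basic vortex. In Section 3, we define $v_*$ and decompose the vorticity. In Section 4, we estimate the interaction of one vortex with all the others. In Section 5, we follow the sign through the array. The three theorems are deduced in Section 6.

\section{An unstable steady flow}

We identify $\R^2$ with $\mathbb C$ and write $\partial=(\partial_1-i\partial_2)/2$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $B_\rho=\{|y|<\rho\}$. The Biot-Savart operator $K[g]=\nabla^\perp\Delta^{-1}g$ is antisymmetric, maps $L^1\cap L^\infty$ to log-Lipschitz fields, and satisfies
\begin{align*}
\|K[g]\|_\infty\le C\|g\|_1^{1/3}\|g\|_4^{2/3}. \tag{2.1}
\end{align*}
The \textit{quadrupole moment} of $g$ is the complex number $m(g)=\int y^2g(y)\dd y$.

A \textit{circular flow} is a field $\Omega(|y|)y^\perp\in C_c^\infty(\R^2)$. Its vorticity is radial and has zero integral, so it is orthogonal to harmonic functions. A sum $V$ of translates of circular flows supported in disjoint closed disks is a steady Euler flow. We set $W=\curl V$ and denote the linearized operator by
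\begin{align*}
Lg=-V\cdot\nabla g-K[g]\cdot\nabla W.
\end{align*}
Let $Z$ be the space of real distributions in $H^{-2}(\R^2)$ supported in $\overline{B_5}$.

\begin{lem}
There exist a circular flow $V^\circ$ and $d>0$ such that the three terms of $V(y)=\sum_{j=-1}^1V^\circ(y-jd)$ are supported in disjoint closed disks in $B_1$, and the following hold.

\noindent (i) There exist $\gamma_0\in(1/2,1)$, a real $\Phi\in C_c^\infty(B_1)$ and a bounded linear functional $\alpha$ on $Z$ such that $L\Phi=\Phi$, $\alpha(\Phi)=1$, $\alpha(e^{sL}g)=e^s\alpha(g)$ and
\begin{align*}
\|e^{sL}(g-\alpha(g)\Phi)\|_Z\le Ce^{\gamma_0s}\|g\|_Z,\qquad s\ge0,\ g\in Z. \tag{2.2}
\end{align*}
\noindent (ii) $m(\Phi)\ne0$.

\noindent (iii) The function $\Psi(y)=-\alpha(K[\delta_y]\cdot\nabla W)$, which is harmonic for $|y|>1$ and tends to zero at infinity, does not vanish identically.
\end{lem}

In the construction we ignore the normalization of the support and of the eigenvalue. They are restored at the end by scaling.

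\subsection{A circular flow}

\begin{prop}
Let $V$ be a finite sum of translates of circular flows supported in disjoint closed disks. Let $L$ act on the elements of $L^2$, or of $H^{-2}$, supported in a fixed closed disk containing $\spt V$. For $c>0$, the spectrum of $L$ in $\{\RE\lambda\ge c\}$ consists of finitely many eigenvalues of finite multiplicity, and the growth bound of $e^{sL}$ on the complementary spectral subspace is less than $c$. The corresponding generalized eigenfunctions are smooth and supported in $\spt\nabla W$.
\end{prop}

\begin{proof}
The derivatives of the flow map of $V$ grow polynomially in time. Hence $-V\cdot\nabla$ generates a group of polynomial growth on each $H^k$, $k\in\mathbb Z$. The operator $g\mapsto K[g]\cdot\nabla W$ gains one derivative and is compact. So the essential growth bound of $e^{sL}$ is at most zero, which gives the first assertion \cite[IV.2.11, IV.2.12, V.3.1]{EN}. The second follows by iterating the formula $g=(\lambda+V\cdot\nabla)^{-1}(h-K[g]\cdot\nabla W)$ for solutions of $(\lambda-L)g=h$.
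\end{proof}

\begin{prop}
There exists a circular flow $V^\circ$, with vorticity $W^\circ$ and linearized operator $L^\circ$, such that the spectrum of $L^\circ$ in $\{\RE\lambda\ge1/8\}$ is one real semisimple eigenvalue $\sigma^\circ>1/8$ of multiplicity two. The eigenfunctions have angular frequencies $\pm2$, and $m$ maps the real eigenspace isomorphically onto $\mathbb C$. The spectral projection $P^\circ$ satisfies
\begin{align*}
m\big(P^\circ(-\nabla^\perp\RE(cy^2)\cdot\nabla W^\circ)\big)=c_1\bar c,\qquad c\in\mathbb C, \tag{2.3}
\end{align*}
with a constant $c_1\neq0$.
\end{prop}

\begin{proof}
As in \cite{CFMS}, we smooth a piecewise constant vortex. Take $0\le\varrho\in C_c^\infty(-1,1)$ with integral one, $|\beta|\le1/10$, a small $\epsilon$ and a large $R$. We define the compactly supported radial function $W^\circ$ by its derivative
\begin{align*}
J(r)=\sum_{j=1}^3\frac{J_j}{\epsilon}\varrho\Big(\frac{r-r_j}{\epsilon}\Big),\qquad (r_1,r_2,r_3)=(1,2,R),\quad J_1=2,\quad J_2=\beta-1.
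\end{align*}
The number $0<J_3=O(R^{-2})$ is determined by $\int r^2J\dd r=0$. The angular velocity $\Omega(r)=-\frac12\int\min(1,s^2/r^2)J(s)\dd s$ then has compact support.

The operator $L^\circ$ commutes with rotations and annihilates radial functions. For $k\ge1$, it maps $f(r)J(r)r^{-1}e^{ik\theta}$ to $(\mathcal L_kf)Jr^{-1}e^{ik\theta}$, where
\begin{align*}
\mathcal L_kf=-ik\Omega f-\frac i2\varphi,\qquad \varphi(r)=\int_0^\infty\min\Big(\frac rs,\frac sr\Big)^kf(s)J(s)\dd s.
\end{align*}
By the formula in the proof of Proposition 2.2, every generalized eigenfunction with frequency $k$ and $\RE\lambda>0$ has this form. Negative frequencies are obtained by complex conjugation. It thus suffices to study $\mathcal L_k$ on $L^2(|J|\dd r)$. If $\mathcal L_kf=\lambda f$ and $\RE\lambda>0$, then
\begin{align*}
\varphi''+\frac{\varphi'}{r}-\frac{k^2}{r^2}\varphi=\frac{ikJ}{r(\lambda+ik\Omega)}\varphi. \tag{2.4}
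\end{align*}

For $k=1$, the solution of (2.4) which is regular at the origin is $r(\lambda+i\Omega)$. It does not decay at infinity. Hence $\mathcal L_1$ has no unstable eigenvalue.

We identify $L^2(|J|\dd r)$ with $L^2(\varrho\dd x)^3$ by $f_j(x)=|J_j|^{1/2}f(r_j+\epsilon x)$. Since $J$ has one sign in each layer, the diagonal blocks of $\mathcal L_k$ are skew-adjoint. For $j<l$, the blocks $(j,l)$ and $(l,j)$ have norm at most $\frac12|J_jJ_l|^{1/2}((r_j+\epsilon)/(r_l-\epsilon))^k$. As $\sqrt{2.2}/16<1/10$, all eigenvalues of $\mathcal L_k$, $k\ge3$, have real part less than $1/10$ for small $\epsilon$ and large $R$.

As $\epsilon\to0$ and $R\to\infty$, the operator $\mathcal L_2$ converges in norm, uniformly in $\beta$. The limit preserves the space of constants in the first two layers and its orthogonal complement. It is skew-adjoint on the latter, and on the former it is similar to
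\begin{align*}
-i\begin{pmatrix}-\beta&(\beta-1)/8\\ 1/4&-\beta/2\end{pmatrix},\quad\textrm{with eigenvalues}\quad \frac{3i\beta}{4}\pm\Big(\frac{1-\beta-2\beta^2}{32}\Big)^{1/2}.
\end{align*}
The square root exceeds $0.16$. Hence for small $\epsilon$ and large $R$, the spectrum of $\mathcal L_2$ in $\{\RE\lambda\ge1/8\}$ is one simple eigenvalue, with real part larger than $1/8$. It depends continuously on $\beta$, and its imaginary part has opposite signs at $\beta=\pm1/10$. We fix $\beta$ so that it is a real number $\sigma^\circ$.

Let $f$ be the eigenvector. For large $r$ we have $\varphi=r^{-2}\int s^2fJ\dd s$. By uniqueness for (2.4), $\int s^2fJ\dd s\ne0$. This proves the assertion on $m$. Since $\mathcal L_2$ is symmetric for the bilinear form $\int f_1f_2J\dd r$, its spectral projection is a non-zero multiple of $f_1\mapsto f\int f_1fJ\dd r$. The function $-\nabla^\perp(r^2e^{2i\theta})\cdot\nabla W^\circ$ corresponds to $f_1=2ir^2$. This gives (2.3) with $c_1\ne0$.
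\end{proof}

\subsection{Three circular flows}

The eigenvalue $\sigma^\circ$ is double because of the rotational symmetry. We split it by a weak interaction.

\begin{proof}[Proof of Lemma 2.1]
Take $V^\circ$ from Proposition 2.3, supported in $B_{R+1}$, and let $d$ be large. We identify a function supported in the three disks with a triple $(g_{-1},g_0,g_1)$ of functions on $B_{R+1}$. Then
\begin{align*}
(Lg)_j=L^\circ g_j+(\mathcal Bg)_j,\qquad (\mathcal Bg)_j=-\sum_{l\ne j}K[g_l](\cdot+(j-l)d)\cdot\nabla W^\circ.
\end{align*}
Let $Y$ be the space of $g\in L^2(B_{R+1})$ with $\int g\dd y=\int yg\dd y=0$. The range of $L^\circ$ lies in $Y$ by the antisymmetry of $K$. The range of $\mathcal B$ lies in $Y^3$ because $W^\circ$ is orthogonal to harmonic functions. By Proposition 2.2, all unstable generalized eigenfunctions of $L$ therefore belong to the invariant space $Y^3$. On this space $\|\mathcal B\|=O(d^{-3})$.

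The resolvent of $L^\circ$ is bounded in $\{\RE\lambda\ge1/8\}$ outside a small disk around $\sigma^\circ$. Let $P$ act as $P^\circ$ on each component. By the perturbation theory of a semisimple eigenvalue \cite[II.2, VII.1]{Kato}, the spectral projection of $L$ for $\{\RE\lambda\ge1/8\}$ is $P+O(d^{-3})$, and the restriction of $L$ to its range is similar, by a map close to the identity, to
\begin{align*}
\sigma^\circ+P\mathcal BP+O(d^{-6}). \tag{2.5}
\end{align*}

We use $m_j=m(g_j)$ as coordinates on the real range of $P$. Outside its disk, an eigenfunction $g_l$ has the stream function $-\RE(m_ly^{-2})/(4\pi)$. In its Taylor expansion at $(j-l)d$, only the quadratic term contributes to $P^\circ$. By (2.3), the map $P\mathcal BP$ is
\begin{align*}
(m_j)\longmapsto c_2d^{-4}Q(\bar m_j),\qquad c_2=-\frac{3c_1}{4\pi},\quad Q_{jl}=|j-l|^{-4}\ (j\ne l),\quad Q_{jj}=0.
\end{align*}
Write $c_2=|c_2|e^{2i\vartheta}$ and $m_j=e^{i\vartheta}(m_j'+im_j'')$ with real $m_j'$, $m_j''$. The map becomes $|c_2|d^{-4}(Qm',-Qm'')$. The matrix $Q$ is symmetric with non-negative entries, and $Q^2$ has positive entries. By the Perron-Frobenius theorem, its largest eigenvalue is simple, exceeds the moduli of the others, and has a positive eigenvector $(e_j)$.

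For large $d$, the real operator (2.5) thus has a real simple eigenvalue $\sigma$ which is larger than the real parts of the others. Its eigenfunction $\Phi$ can be normalized so that $m(\Phi)=\sum_jm(\Phi_j)\to e^{i\vartheta}\sum_je_j\ne0$ as $d\to\infty$. Let $g\mapsto\alpha(g)\Phi$ be the spectral projection. On $Y^3$, the functional $\alpha$ converges to a positive multiple of $\sum_je_j\RE(e^{-i\vartheta}m(P^\circ g_j))$. For fixed $|y|>R+1$, it follows from (2.3) that $\Psi(y)\to\RE(c_3y^{-2})$ with $c_3\ne0$. Hence for large $d$ the function $\Psi$, which is harmonic in the connected complement of the three disks, does not vanish on any open set there.

We fix such $d$, and replace $V$ by $(\sigma\rho)^{-1}V(\rho y)$ with large $\rho$. The estimate (2.2) follows from Proposition 2.2.
\end{proof}

\subsection{A viscous quadrupole}

For $\kappa>0$, let $\Xi$ be the solution of the planar vorticity equation
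\begin{align*}
\partial_s\Xi+\D(K[\Xi]\Xi)=\kappa\Delta\Xi,\qquad \Xi(0)=W. \tag{2.6}
\end{align*}
It is smooth, decays rapidly in space, and $\int\Xi\dd y=\int y\,\Xi\dd y=0$. By (2.1) and the Duhamel formula, it is the only weak solution in $L^\infty_{\mathrm{loc}}([0,\infty);L^1\cap L^4)$.

\begin{lem}
There exist $\kappa>0$ and $y_*$ with $|y_*|=10$ such that $c_*=\partial^2\Psi(y_*)$ satisfies
\begin{align*}
c_0:=-\RE(c_*m(\Phi))>0,\qquad S_*(s):=\RE(c_*m(\Xi(s)))\not\equiv0.
\end{align*}
Moreover, $|S_*(s)|\le Cs$.
\end{lem}

\begin{proof}
Regard $U=K[\Xi]$ as a complex function, so that $\Xi=-2i\partial U$. Then $m(W)=0$ and
\begin{align*}
\frac{\mathrm d}{\mathrm ds}m(\Xi)=2\int yU\Xi\dd y=2i\int U^2\dd y.
\end{align*}
The energy inequality gives $|m(\Xi(s))|\le Cs$. By the energy estimate for the difference, $U(s/\kappa)\to e^{s\Delta}V$ in $L^2$ as $\kappa\to\infty$. If $\psi$ is the compactly supported stream function of $V^\circ$, then
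\begin{align*}
\RE\int(e^{s\Delta}V)^2\dd y=\frac1{4\pi^2}\int e^{-2s|k|^2}|\hat\psi(k)|^2(k_2^2-k_1^2)(1+2\cos(dk_1))^2\dd k.
\end{align*}
The function $\hat\psi$ is radial and analytic, and the angular mean of the product of the last two factors is $\frac32d^2|k|^4+O(|k|^6)$. The integral is therefore the Laplace transform of a non-zero function, and is non-zero for some $s$. We can thus fix $\kappa$ and $s_0$ with $m(\Xi(s_0))\ne0$.

By Lemma 2.1 (iii), $\partial^2\Psi$ is a non-zero holomorphic function in $\{|y|>1\}$ which vanishes at infinity. For $c\ne0$, the restriction of $\RE(c\,\partial^2\Psi)$ to $\{|y|=10\}$ is then analytic, non-zero and of mean zero. So it is negative on an arc and has finitely many zeros. We apply this to $c=m(\Phi)$ and $c=m(\Xi(s_0))$.
\end{proof}

\section{Localization}

We now define the datum and split the vorticity into parts attached to the individual vortices. Let $a\in(1,2)$ be a number to be fixed in Section 5. We set
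\begin{equation*}
\begin{gathered}
A_n=a^n,\qquad \ell_n=\frac1{n!},\qquad x_n=-y_*\sum_{i\ge n}\ell_i,\qquad \nu_N=\kappa A_N\ell_N^2,\\
v_*(x)=\sum_{n\ge1}A_n\ell_nV\Big(\frac{x-x_n}{\ell_n}\Big).
\end{gathered}
\tag{3.1}
\end{equation*}
Since $x_{n+1}-x_n=\ell_ny_*$, the terms have disjoint supports. The series converges in $W^{1,q}$ for all $q<\infty$, and $|x|\curl v_*$ is bounded.

From now on, $C$ and $c$ denote positive constants which depend only on the objects of Section 2 and on the functions $\phi,\chi$ fixed below. In particular they do not depend on $a$. We write $C_a$ and $c_a$ for constants which may also depend on $a$.

\subsection{Reduction to the plane}

Let $v_N$ be as in Theorem 1.3, with $B=B_{2\rho}$. We multiply $v_N$ by a fixed cut-off function supported in $B$ and equal to one on $B_\rho$, and call the result $v$. We write $\nu=\nu_N\le1$ and mostly suppress the index $N$. Let $\Lambda$ bound $v$, $\D v$ and all the norms in Theorem 1.3. Let $w_j$ solve the linear problem
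\begin{align*}
\partial_tw_j+\D(vw_j)=\nu\Delta w_j\quad\textrm{in}\ \R^2\times(0,T),\qquad w_j(x,0)=A_jW\Big(\frac{x-x_j}{\ell_j}\Big), \tag{3.2}
\end{align*}
and set $w_{\ge j}=\sum_{i\ge j}w_i$. We have $\int w_j\dd x=0$. For $t\le1/\Lambda$, the $L^1$-contraction, the maximum principle and (2.1) give
\begin{equation*}
\begin{gathered}
\|w_j\|_\infty\le CA_j,\qquad \|w_{\ge j}\|_q\le CA_j\ell_j^{2/q}\quad(q=1,4),\\
\|K[w_{\ge j}]\|_\infty\le CA_j\ell_j.
\end{gathered}
\tag{3.3}
\end{equation*}
Since $v$ is bounded, (3.2) is the forward equation of the diffusion
\begin{align*}
\mathrm d\mathsf x_t=v(\mathsf x_t,t)\dd t+\sqrt{2\nu}\dd\mathsf b_t,
\end{align*}
where $\mathsf b$ is a Brownian motion. We call its trajectories \textit{paths}. For $\varphi\ge0$,
\begin{align*}
\int\varphi|w_j(t)|\dd x\le\int\mathbb E_x[\varphi(\mathsf x_t)]\,|w_j(x,0)|\dd x. \tag{3.4}
\end{align*}

\begin{prop}
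There exist $T',\Lambda'>0$, independent of $N$, such that $b=v-K[w_{\ge1}]$ satisfies
\begin{align*}
|b(x,t)-b(x',t)|\le\Lambda'\Big(|x-x'|\log\Big(e+\frac1{|x-x'|}\Big)+\nu\Big) \tag{3.5}
\end{align*}
for $x,x'\in B_{\rho/8}$ and almost every $t\le T'$.
\end{prop}

\begin{proof}
In $B_\rho$, the function $\curl b=\omega_N-w_{\ge1}$ solves the equation in (1.2) with the bounded initial value $k_N$. It is bounded in $L^\infty_tL^4_x$ uniformly in $N$. For fixed $\nu$, local estimates for the heat equation show that it is locally bounded and locally in $L^2_tH^1_x$, up to $t=0$. Let $k'=\Lambda(k+1)$, $k(0)=\Lambda$. Then $\Theta=(|\curl b|-k(t))_+^4$ vanishes at $t=0$ and satisfies
\begin{align*}
\partial_t\Theta+\D(v\Theta)-\nu\Delta\Theta\le5\Lambda\Theta.
\end{align*}
For $\Lambda_1$ large in terms of $\Lambda$ and $\rho$, the weight $\varphi=\exp(-(|x|^2+\Lambda_1t)/\sqrt\nu)$ satisfies $(\partial_t+v\cdot\nabla+\nu\Delta+5\Lambda)\varphi\le0$ in $B_\rho$. We test with the product of $\varphi$ and a cut-off function supported in $B_\rho$ and equal to one on $B_{\rho/2}$. The terms with derivatives of the cut-off function are $O(e^{-\rho^2/(4\sqrt\nu)})$. Hence $\int_{B_{\rho/4}}\Theta\dd x=O(e^{-\rho^2/(8\sqrt\nu)})$ for $\Lambda_1t\le\rho^2/16$.

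Thus in $B_{\rho/4}$ the function $\curl b$ is the sum of a uniformly bounded function and a function of size $O(\nu)$ in $L^4$. Since $b$ and $\D b$ are uniformly bounded, (3.5) follows from the interior estimate for the div-curl system.
\end{proof}

\subsection{Moving frames}

Fix a radial function $0\le\phi\in C_c^\infty(\{13<|y|<14\})$ with integral one, and a cut-off function $\chi\in C_c^\infty(B_5)$ equal to one on $B_4$. Since $K[\phi]=0$ in $B_{13}$,
\begin{align*}
\int\phi K[g]\dd y=0\qquad\textrm{if}\ \spt g\subset B_{13}. \tag{3.6}
\end{align*}
We define the center of the $j$-th vortex by
\begin{align*}
\xi_j'(t)=\int\phi(y)v(\xi_j(t)+\ell_jy,t)\dd y,\qquad \xi_j(0)=x_j. \tag{3.7}
\end{align*}
The \textit{$j$-th frame} is the coordinate $y=(x-\xi_j(t))/\ell_j$. As functions of this coordinate, we set
\begin{gather*}
U_j=\frac{v-\xi_j'}{A_j\ell_j},\qquad \Xi_j=\frac{w_{\ge j}}{A_j},\qquad V_j=e^{\nu t\ell_j^{-2}\Delta}V,\qquad W_j=\curl V_j,\\
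g_j=\frac{w_j}{A_j}-W_j,\qquad G_j=\chi g_j,\qquad f_j=U_j-V_j-K[G_j].
\end{gather*}
Thus $G_j$ is the perturbation of the $j$-th vortex and $f_j$ is the external field acting on it. We shall follow the quantities
\begin{gather*}
\alpha_j=\alpha(G_j),\qquad X_j(t)=A_j\int_0^t\|U_j-V_j\|_{L^\infty(B_5)}\dd t',\qquad F_j=\|f_j\|_{L^\infty(B_5)},\\
M_j=\int_{|y|\le j/2}y^2\,\Xi_j\dd y,\qquad S_j=\RE(c_*M_j),\qquad \zeta_j=\frac{\xi_{j+1}-\xi_j}{\ell_j}.
\end{gather*}
At $t=0$ we have $G_j=0$ and $\zeta_j=y_*$.

\section{Interaction estimates}

In this section we reduce the evolution of the $n$-th vortex to a differential inequality for $\alpha_n$. Throughout, $n$ is large and $N>n$. How large $n$ must be may depend on $a,\Lambda,\rho,T$, but not on $N$. We assume that
\begin{align*}
\gamma:=a^{-1/2}\ge(1+\gamma_0)/2, \tag{4.1}
\end{align*}
and note that $\gamma<1<a\gamma$. We set
\begin{align*}
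T_n=\frac{(\log n)^2}{A_n},\qquad \delta=n^{-1/2},\qquad \varepsilon=a(n+1)^{-4}.
\end{align*}
Since $A_j\ell_j^2$ is decreasing,
\begin{align*}
\nu\le\kappa A_{n+1}\ell_{n+1}^2,\qquad \nu T_n\le C\ell_{n+1}^2(\log n)^2. \tag{4.2}
\end{align*}

The symbol $\ngl$ stands for a \textit{negligible} quantity. By this we mean one which is $O(\exp(-c'n^{2/3}))$ for some $c'>0$, uniformly in $N$ and in all other variables. This class is stable under positive powers and under multiplication by $\exp(C(\log n)^2)$. Let $\mathcal E_n$ be the event
\begin{align*}
\sqrt{2\nu}\sup_{t\le T_i}|\mathsf b_t|\le\sqrt i\,\ell_{i+1}\qquad\textrm{for all}\ n\le i<N.
\end{align*}
By (4.2), its complement has probability at most $C\sum_{i\ge n}\exp(-ci/(\log i)^2)$, which is negligible.

We say that the $n$-th vortex is \textit{controlled up to time} $t_n\in[0,T_n]$ if the following two conditions hold.

\smallskip
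\noindent (a) On $\mathcal E_n$, paths starting in $\spt w_{\ge n}(0)$ satisfy $|\mathsf x_t-\xi_n(t)|\le12\ell_n$ for $t\le t_n$.

\noindent (b) For $0\le t<t_n$ and harmonic $H$ in $B_{13}$ with $|H|\le1$,
\begin{align*}
\Big|\int_{B_{12}}H\,\Xi_n(t)\dd y\Big|\le e^{\gamma A_n(t-t_n)}.
\end{align*}
With the same definition, the $N$-th vortex is trivially controlled up to $t_N=0$.

Suppose that the $(n+1)$-th vortex is controlled up to $t_{n+1}$. On $[0,T_n]$ we use the time variable and the envelope
\begin{align*}
\tau=A_n(t-t_{n+1}),\qquad E=\varepsilon\min(e^{a\gamma\tau},e^{\gamma\tau}).
\end{align*}
For a function $\varphi$ of time, let $\varphi^*(t)$ be the essential supremum of $e^{\gamma A_n(t-t')}|\varphi(t')|$ over $0\le t'\le t$. Then $\varphi^{**}=\varphi^*$, $E^*=E$ and
\begin{align*}
\Big(\int_0^te^{\lambda(t-t')}\varphi(t')\dd t'\Big)^*\le\frac{\varphi^*}{\gamma A_n-\lambda},\qquad \lambda<\gamma A_n. \tag{4.3}
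\end{align*}
Since $|\tau|\le(\log n)^2$, we have $\ngl^*=\ngl\le E/n^2$.

\begin{lem}
There exists $\eta_0\in(0,1/2)$, independent of $a$, such that the following holds for large $n$. Let the $(n+1)$-th vortex be controlled up to $t_{n+1}$, and let $X_n^*+E\le\eta_0$ on $[0,\bar t]\subset[0,T_n]$. Then (a) holds with $\bar t$ in place of $t_n$, and on this interval
\begin{align*}
X_n^*&\le C(\alpha_n^*+E),\qquad F_n^*\le CE+\delta X_n^*, \tag{4.4}\\
\Big|\frac{\mathrm d\alpha_n}{\mathrm d\tau}-\alpha_n-\varepsilon S_{n+1}\Big|&\le C(\delta+X_n^*)(X_n^*+E), \tag{4.5}\\
|S_n+c_0\alpha_n|&\le C(\delta+X_n^*)X_n^*+CE, \tag{4.6}\\
\Big|\int_{B_{12}}H\,\Xi_n\dd y\Big|&\le C(X_n^*+E)\quad\textrm{for $H$ as in (b)}, \tag{4.7}\\
|S_{n+1}|&\le\begin{cases}Ce^{a\gamma\tau},&\tau<0,\\ C(1+\tau)^3,&\tau\ge0.\end{cases} \tag{4.8}
\end{align*}
\end{lem}

Vortices with index below $n/2$ will be treated as a part of the background. In the rest of this section, the indices $i,j$ are at least $n/2$. We set $\Sigma=\sum_{j<n}a^{j-n}X_j^*$ and work first on a subinterval $[0,\bar t_1]$ of $[0,\bar t]$ on which
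\begin{align*}
\Sigma+\max_{j<n}X_j\le\delta,\qquad \max_{j\le n}|\zeta_j-y_*|\le1. \tag{4.9}
\end{align*}
This assumption will be removed at the end. Since $|\xi_j|\le C\ell_j+\Lambda T_n$, the estimate (3.5) is available near all the centers.

\subsection{A single vortex}

\begin{prop}
Let $j\le n$. If $\sqrt{2\nu}\sup_{t\le T_n}|\mathsf b_t|\le\ell_j/2$, paths starting in $\spt w_j(0)$ stay in the disk $B_4$ of the $j$-th frame. In this frame,
\begin{align*}
K[w_j]&=A_j\ell_j(V_j+K[G_j])+A_n\ell_{n+1}\,\ngl, \tag{4.10}\\
\|G_j\|_4&\le CX_j+\ngl, \tag{4.11}
\end{align*}
and the term $V_j$ in (4.10) can be omitted for $|y|\ge1$.
\end{prop}

\begin{proof}
Let $\theta_j$ denote a quantity of the form $C\exp(-c\ell_j^2/(\nu T_n))$. By (4.2) and $\ell_j/\ell_{n+1}>n$, the product $(\ell_j/\ell_{n+1})\theta_j$ is negligible. Outside $B_1$, the $L^1$- and $L^\infty$-norms of $V_j$ and $W_j$ are at most $\theta_j$. The heat flow of a circular flow has circular streamlines, so that only cross terms contribute to $V_j\cdot\nabla W_j$. Hence $|V_j\cdot\nabla W_j|\le\theta_j$ everywhere.

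While a path is in $\{1\le|y|\le4\}$, the drift moves it by at most $X_j+\ngl<1$, and the Brownian term by at most $1$. So it cannot cross this annulus. By (3.4), $\|g_j\|_{L^1(|y|\ge4)}\le\theta_j$. As $g_j$ is bounded, (4.10) follows from (2.1).

We apply the log-Lipschitz estimate to $K[w_1+\dots+w_j]$, and use (3.3), (3.5) and $\log(1/\ell_j)\le n^2$. This gives the rough bound $|U_j|\le n^3$ on $B_{14}$. Moreover, $|\D U_j|\le\Lambda/A_j$ is negligible. With $s=A_jt$ and $\kappa_j=\nu/(A_j\ell_j^2)$, we obtain from (3.2)
\begin{align*}
\partial_sG_j+\D(U_jG_j)-\kappa_j\Delta G_j=-\chi(U_j-V_j)\cdot\nabla W_j+r_0+\kappa_j\D r_1, \tag{4.12}
\end{align*}
where
\begin{align*}
r_0=g_j(U_j\cdot\nabla\chi+\kappa_j\Delta\chi)-\chi W_j\D U_j-\chi V_j\cdot\nabla W_j,\qquad r_1=-2g_j\nabla\chi
\end{align*}
are negligible in $L^4$. We multiply (4.12) by $G_j^3$ and use the dissipation to absorb the gradient in the last term. This yields
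\begin{align*}
\frac{\mathrm d}{\mathrm ds}\|G_j\|_4^4\le C\|U_j-V_j\|_{L^\infty(B_5)}\|G_j\|_4^3+\ngl,
\end{align*}
and (4.11) follows by integration.
\end{proof}

We next use the linearized equation in the weak norm of $Z$. A similar combination of a weak and a strong norm is used in \cite{BGS} to prove nonlinear instability.

\begin{prop}
For $j\le n$ and $s=A_jt$,
\begin{equation*}
\begin{gathered}
\partial_sG_j=LG_j-f_j\cdot\nabla W+R_j,\\
\|R_j\|_Z\le C(\delta+X_j)(X_j+F_j)+\ngl.
\end{gathered}
\tag{4.13}
\end{equation*}
If $\eta_0$ is small, then
\begin{align*}
\|G_j-\alpha_j\Phi\|_Z^*&\le C\big(F_j^*+(\delta+X_j)X_j^*\big)+\ngl, \tag{4.14}\\
X_j^*&\le C(\alpha_j^*+F_j^*)+\ngl, \tag{4.15}\\
X_j^*&\le C_aa^{j-n}F_j^*+\ngl\qquad\textrm{for}\ j<n. \tag{4.16}
\end{align*}
\end{prop}

\begin{proof}
Since $U_j-V_j=K[G_j]+f_j$, the equation (4.12) takes the form (4.13) with
\begin{align*}
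R_j=-\D((U_j-V)G_j)+\kappa_j\Delta G_j-(U_j-V_j)\cdot(\chi\nabla W_j-\nabla W)+r_0+\kappa_j\D r_1.
\end{align*}
By (4.2), $\kappa_j+\|V_j-V\|_{C^2}\le\delta$. The bound for $R_j$ follows from this and (4.11). The Duhamel formula, (2.2), (4.1) and (4.3) give (4.14), because $X_j$ is non-decreasing and at most one.

The map $K:L^4(B_5)\to C(\overline{B_5})$ is compact. Hence for every $\theta>0$ there is $C_\theta$ such that $\|K[G]\|_{L^\infty(B_5)}\le\theta\|G\|_4+C_\theta\|G\|_Z$. By the definition of $X_j$ and (4.3),
\begin{align*}
X_j^*\le\gamma^{-1}a^{j-n}\big(\|K[G_j]\|_{L^\infty(B_5)}^*+F_j^*\big). \tag{4.17}
\end{align*}
We insert (4.11) and (4.14), and take first $\theta$ and then $\eta_0$ small. This proves (4.15).

For $j<n$ we have $\gamma A_n-A_j\ge(a\gamma-1)A_j$ and $X_j\le\delta$. Applying $\alpha$ to (4.13) and using (4.3), we find $\alpha_j^*\le C_a(F_j^*+\delta X_j^*)+\ngl$. By (4.15), $X_j^*\le C_aF_j^*+\ngl$. Substituting this and (4.11) in (4.17) gives (4.16).
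\end{proof}

\subsection{Larger vortices}

For $j\le n$, let $\mathcal D_j$ be the disk $B_{14}$ of the $j$-th frame. Let $\mathcal D_{n+1}$ be the disk $\{|y-y_*|\le3\}$ of the $n$-th frame. By (4.9), for $i<j\le n$ the disk $\mathcal D_j$ lies in the set $\{|y-y_*|\le2\}$ of the $i$-th frame.

\begin{prop}
For $j\le n+1$, the field $b_j=v-K[w_{\ge j}]$ satisfies
\begin{align*}
|b_j(x)-b_j(x')|\le CA_n\Big(\sum_{i<j}a^{i-n}X_i+\ngl\Big)(|x-x'|+\ell_{n+1}),\quad x,x'\in\mathcal D_j. \tag{4.18}
\end{align*}
Moreover, for $j\le n$,
\begin{align*}
|\zeta_j-y_*|\le C(X_n^*+\delta). \tag{4.19}
\end{align*}
\end{prop}

\begin{proof}
The vortices with index below $n/2$ have total vorticity at most $C_aa^{n/2}$ in $L^1\cap L^\infty$. By the log-Lipschitz estimate, (3.5) and (4.2), their field and $b$ contribute only to the negligible term in (4.18). For $n/2\le i<j$, the disk $\mathcal D_j$ lies in the set $\{|y|\ge6\}$ of the $i$-th frame, where $|\nabla K[G_i]|\le C\|G_i\|_4$. Thus (4.18) follows from (4.10) and (4.11).

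The difference $\xi_{j+1}'-\xi_j'$ is a difference of two averages of $v=b_j+K[w_j]+K[w_{\ge j+1}]$. Both are taken over subsets of $\{6\le|y|\le14\}$ in the $j$-th frame. By (4.18), Proposition 4.2 and (3.3),
\begin{align*}
|\zeta_j'|\le CA_n(\Sigma+X_n+1/n).
\end{align*}
We integrate and use (4.3) to obtain (4.19).
\end{proof}

\subsection{Smaller vortices}

We work in the $n$-th frame, write $\zeta=\zeta_n$, and set
\begin{align*}
\mu(y)=\frac{w_{\ge n+1}}{A_n}=a\,\Xi_{n+1}(y'),\quad y'=(n+1)(y-\zeta),\qquad I=\sup_{|y-y_*|\ge3}|K[\mu]|.
\end{align*}
By (4.18) for $j=n+1$, we have for $|y'|\le n$
\begin{align*}
\Big|U_{n+1}-K[\Xi_{n+1}]+\int\phi K[\Xi_{n+1}]\Big|(y')\le C(X_n+\Sigma+\ngl)(1+|y'|). \tag{4.20}
\end{align*}

\begin{prop}
On $\mathcal E_n$, paths starting in $\spt w_{\ge n+1}(0)$ stay in $\{|y-\zeta|<1/2\}$. For $\tau\ge0$,
\begin{align*}
\int_{|y'|\le(n+1)/2}(1+|y'|)^3|\Xi_{n+1}|\dd y'\le C(1+\tau)^3. \tag{4.21}
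\end{align*}
The bound (4.8) holds for $|M_{n+1}|$. If $H$ is harmonic and $|H|\le1$ in $\{|y-\zeta|<1\}$, then
\begin{align*}
\Big|\int_{|y-\zeta|\le1/2}H\mu\dd y-\varepsilon\RE\big(M_{n+1}\partial^2H(\zeta)\big)\Big|\le\frac Cn(X_n^*+\Sigma+E). \tag{4.22}
\end{align*}
Moreover,
\begin{align*}
I\le CE+\frac Cn(X_n^*+\Sigma),\qquad \|f_n-K[\mu]\|_{L^\infty(B_5)}\le C\Sigma+\ngl. \tag{4.23}
\end{align*}
\end{prop}

\begin{proof}
Let $y'_t$ be the position of a path in the $(n+1)$-th frame. On $\mathcal E_n\subset\mathcal E_{n+1}$ we have $|y_t'|\le12$ for $t\le t_{n+1}$. By (3.3), $|K[\Xi_{n+1}]|\le C$, and by (4.3), $\int(X_n+\Sigma)\dd\tau\le C$. For $t\ge t_{n+1}$, (4.20) and the Gronwall inequality therefore give
\begin{align*}
|y_t'|\le C\Big(1+\tau+\frac{\sqrt{2\nu}}{\ell_{n+1}}\sup_{t_{n+1}\le t'\le t}|\mathsf b_{t'}-\mathsf b_{t_{n+1}}|\Big)
\end{align*}
as long as $|y'|\le n$. On $\mathcal E_n$ the right-hand side is at most $C\sqrt n$. This proves the first assertion. By (4.2), the third moment of the last term is at most $C\tau^{3/2}$. So (4.21) follows from (3.4).

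The part of $\mu$ outside $\{|y-\zeta|\le1/2\}$ is negligible in $L^1$, and by (2.1) so is its velocity. For $\tau<0$, the same is true for the part of $\Xi_{n+1}$ outside $B_{12}$. Hence the bound for $M_{n+1}$ follows from (b) if $\tau<0$ and from (4.21) if $\tau\ge0$. In particular, $\varepsilon|M_{n+1}|\le CE$.

By (3.6), the $\phi$-averages of $K[G_n]$ and $K[\mu]$ are zero and negligible, respectively. Since $\int\phi U_n\dd y=0$, (4.10) and (4.18) give the second estimate in (4.23), and also
\begin{align*}
|U_n-K[\mu]|\le C(X_n+\Sigma)+\ngl\qquad\textrm{for}\ |y-y_*|\le3.
\end{align*}

We next estimate the dipole moment $D=\int(y-y_*)\chi_1\mu\dd y$. Here, $\chi_1$ is a fixed cut-off function supported in $\{|y-y_*|<3\}$ and equal to one on $\{|y-y_*|\le2\}$. Initially $D=0$. By (3.2), $|U_n|\le n^3$ and $\int K[\mu]\mu\dd y=0$,
\begin{align*}
\frac{\mathrm dD}{\mathrm d\tau}=\int\chi_1(U_n-K[\mu])\mu\dd y+\ngl.
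\end{align*}
As $\|\mu\|_1\le Cn^{-2}$, it follows that $|D|\le Cn^{-2}(X_n^*+\Sigma)+\ngl$.

We now expand $H$ at $\zeta$. The constant term has a negligible contribution because $\int\mu\dd y=0$. The linear term contributes at most $C|D|+\ngl$. The quadratic term gives exactly $\varepsilon\RE(M_{n+1}\partial^2H(\zeta))$. The remainder is a harmonic function of $y'$ bounded by $Cn^{-3}|y'|^3$. It contributes at most $CE/n$, by (b) if $\tau<0$ and by (4.21) if $\tau\ge0$. This proves (4.22). Taking for $H$ the components of the Biot-Savart kernel, we obtain the bound for $I$.
\end{proof}

\begin{proof}[Proof of Lemma 4.1]
Let $j<n$. By (3.6) and (4.10), $A_j\ell_jF_j$ is at most $A_n\ell_{n+1}\ngl$ plus the oscillation of $v-K[w_j]$ over the subset $B_5\cup\spt\phi$ of the $j$-th frame. This set does not meet $\mathcal D_i$ for $i>j$. On it we have $|K[w_{\ge n+1}]|\le A_n\ell_nI$, and $|K[w_i]|\le CA_i\ell_iX_i+A_n\ell_i\,\ngl$ for $j<i\le n$. Since $\ell_i/\ell_j\le2/n$, (4.18) and (4.23) give
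\begin{align*}
a^{j-n}F_j^*\le C\sum_{i<j}a^{i-n}X_i^*+\frac Cn(X_n^*+\Sigma+E).
\end{align*}
We combine this with (4.16) and apply the discrete Gronwall inequality in $j$, using $\sum_{i<n}a^{i-n}\le C_a$. This bounds $X_j^*$, and hence $\Sigma$, by $C_an^{-1}(X_n^*+\Sigma+E)$. For large $n$ we conclude that
\begin{align*}
\Sigma+\max_{j<n}X_j^*\le\frac{C_a}n(X_n^*+E). \tag{4.24}
\end{align*}
If $\eta_0$ is small, (4.24) and (4.19) show that both inequalities in (4.9) are strict. By continuity, (4.9) holds on all of $[0,\bar t]$.

The property (a) and (4.8) are contained in Propositions 4.2 and 4.5. The bound for $F_n^*$ follows from (4.23) and (4.24), and then (4.15) gives the bound for $X_n^*$.

By (4.23), the definition of $\Psi$, (4.22) and (4.24),
\begin{align*}
-\alpha(f_n\cdot\nabla W)&=\int_{|y-\zeta|\le1/2}\Psi\mu\dd y+O(\Sigma)+\ngl\\
&=\varepsilon\RE\big(M_{n+1}\partial^2\Psi(\zeta)\big)+O\big(\delta(X_n^*+E)\big).
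\end{align*}
By (4.19), replacing $\zeta$ with $y_*$ causes an error of at most $C(X_n^*+\delta)E$. Thus (4.5) follows by applying $\alpha$ to (4.13).

Finally, $\Xi_n=W_n+g_n+\mu$ is negligible in $L^1$ outside $B_{12}$. The function $W_n$ is a sum of three functions of zero integral, each radial about a point of $B_1$. For $H$ as in (b), the mean value property shows that $\int_{B_{12}}HW_n\dd y$ is negligible. By (4.22),
\begin{align*}
\int_{B_{12}}H\,\Xi_n\dd y=\int HG_n\dd y+O(E+\delta X_n^*).
\end{align*}
This and (4.11) give (4.7). For (4.6), we take a multiple of $\RE(c_*y^2)$ as $H$, and use (4.14) and $\RE(c_*m(\Phi))=-c_0$.
\end{proof}

\section{Propagation of a sign}

We apply Lemma 4.1 successively for $n=N-1,N-2,\dots$. In this section, $o(1)$ denotes a quantity which tends to zero as $n\to\infty$, uniformly in $N>n$ and in time.

\begin{lem}
There exist $\eta>0$, $a\in(1,2)$ and $\sigma\in\{\pm1\}$, independent of the sequence $v_N$, such that the following holds for all large $n$ and all $N>n$. Set $\sigma_n=(-1)^{N-n}\sigma$. The $n$-th vortex is controlled up to some time $t_n$, and
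\begin{gather*}
\sigma_n\alpha_n(t_n)\ge\eta/2;\qquad \sigma_n\alpha_n\ge-o(1)\quad\textrm{and}\quad F_n=o(1)\quad\textrm{on}\ [0,t_n], \tag{5.1}\\
-\sigma_nA_{n-1}\int_0^{t_n}e^{A_{n-1}(t_n-t)}S_n(t)\dd t\ge\frac{c_0\eta}{8(a-1)}. \tag{5.2}
\end{gather*}
Moreover, Lemma 4.1 applies on $[0,t_n]$.
\end{lem}

Suppose that the $(n+1)$-th vortex is controlled up to $t_{n+1}$. We regard all quantities as functions of $\tau\ge\tau_0=-A_nt_{n+1}$ and set
\begin{align*}
\mathcal J(\tau)=\int_{\tau_0}^\tau e^{-\tau'}S_{n+1}(\tau')\dd\tau',\qquad \tau_1=\log n.
\end{align*}
Since $a>1$ and $t_{n+1}\le T_{n+1}$, the condition $\tau\le5\log n$ implies $t<T_n$ for large $n$.

\begin{prop}
On $[\tau_0,\tau_1]$, Lemma 4.1 applies and
\begin{align*}
X_n^*+\alpha_n^*+E\le C_a\varepsilon e^\tau,\qquad e^{-\tau}\alpha_n=\varepsilon(\mathcal J(\tau)+o(1)). \tag{5.3}
\end{align*}
Moreover, with a constant $C_1$ independent of $a$,
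\begin{align*}
|\mathcal J(\tau_1)-\mathcal J(\tau)|\le C_1e^{-\tau/2},\qquad 0\le\tau\le\tau_1. \tag{5.4}
\end{align*}
\end{prop}

\begin{proof}
As long as Lemma 4.1 applies, (4.8) and $a\gamma>1$ give $|\mathcal J|\le C_a'$ for a constant $C_a'$. Suppose in addition that $e^{-\tau}|\alpha_n|\le(C_a'+1)\varepsilon$ up to some time not exceeding $\tau_1$. Since $\gamma<1$ and $E\le\varepsilon e^\tau$, the first estimate in (5.3) then follows from (4.4). In particular, $X_n^*+E\le C_an^{-3}\le\delta$. By (4.5),
\begin{align*}
|e^{-\tau}\alpha_n-\varepsilon\mathcal J(\tau)|\le C_a\varepsilon\delta(\tau-\tau_0)\le C_a\varepsilon\delta(\log n)^2=\varepsilon\,o(1).
\end{align*}
Both assumptions are thereby strictly improved. By continuity they hold up to $\tau_1$. The estimate (5.4) follows from (4.8).
\end{proof}

The first signal is created by the viscosity.

\begin{prop}
For $n=N-1$ and $t_N=0$,
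\begin{align*}
\lim_{N\to\infty}\mathcal J(\tau_1)=\mathcal J_*(a):=\int_0^\infty e^{-\tau}S_*(a\tau)\dd\tau.
\end{align*}
\end{prop}

\begin{proof}
In the time variable $s=A_Nt=a\tau$, we have
\begin{align*}
\partial_s\Xi_N+\D(U_N\Xi_N)=\kappa\Delta\Xi_N.
\end{align*}
The sequence $\Xi_N$ is bounded in $L^1\cap L^4$ by (3.3), and $\Xi_N(0)\to W$ in $L^1$. On bounded time intervals it is tight by Proposition 4.5. By (5.3) and (4.24), the right-hand side of (4.20) tends to zero locally uniformly.

Hence along a subsequence, $\Xi_N$ converges weakly in $L^4$, locally uniformly in $s$, and $K[\Xi_N]$ converges locally uniformly. After a time-dependent translation, the limit solves (2.6), and so equals $\Xi$. A translation does not change $m(\Xi)$, since the integral and the first moments of $\Xi$ vanish. By (4.21), $S_N\to S_*(s)$ for each $s$, and this holds for the whole sequence. We conclude by (4.8) and dominated convergence.
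\end{proof}

\begin{proof}[Proof of Lemma 5.1]
The number $\eta$ will be taken small in terms of $\eta_0$, $c_0$ and the constants $C$ in Lemma 4.1. None of these depends on $a$. We then choose $a\in(1,2)$ so close to one that (4.1) holds and
\begin{align*}
\frac{c_0\eta}{8(a-1)}\ge C_1+1,\qquad \mathcal J_*(a)\ne0. \tag{5.5}
\end{align*}
This is possible because $a\mathcal J_*(a)$ is the Laplace transform of $S_*\not\equiv0$ at $1/a$, so that its zeros do not accumulate at $a=1$. We set $\sigma=-\operatorname{sgn}\mathcal J_*(a)$.

We argue by downward induction on $n$, and first observe that
\begin{align*}
\sigma_n\mathcal J(\tau_1)\ge c_a:=\min(1,|\mathcal J_*(a)|/2). \tag{5.6}
\end{align*}
For $n=N-1$ this follows from Proposition 5.3. For $n<N-1$, the inequality (5.2) for the index $n+1$ and (5.5) give $\sigma_n\mathcal J(0)\ge C_1+1$, and (5.6) follows from (5.4).

Set $z=\sigma_ne^{-\tau_1}\alpha_n(\tau_1)$. By (5.3) and (5.6), $c_a\varepsilon/2\le z\le C_a\varepsilon$. For $\tau_1/2\le\tau\le\tau_1$, (5.3) and (5.4) give $|\alpha_n(\tau)|=(1+o(1))ze^\tau$. For $\tau\le\tau_1/2$,
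\begin{align*}
e^{\gamma(\tau_1-\tau)}|\alpha_n(\tau)|\le C_aze^{\tau_1}n^{-(1-\gamma)/2}.
\end{align*}
Hence
\begin{align*}
\alpha_n^*(\tau_1)=(1+o(1))ze^{\tau_1},\qquad E=o(1)ze^\tau\quad\textrm{for}\ \tau\ge\tau_1. \tag{5.7}
\end{align*}
In this way the dependence of the constants on $a$ has disappeared by the time $\tau_1$.

Define $\tau_2$ by $ze^{\tau_2}=\eta$, and set $t_n=t_{n+1}+\tau_2/A_n$. Since $|\tau_2-4\log n|\le C_a$, we have $\tau_2>\tau_1$ and $t_n<T_n$. We claim that on $[\tau_1,\tau_2]$,
\begin{align*}
X_n^*+E\le\eta_0,\qquad |\sigma_ne^{-\tau}\alpha_n-z|\le z/2. \tag{5.8}
\end{align*}
As long as (5.8) holds, (5.7) and (4.4) give
\begin{align*}
X_n^*+E\le Cze^\tau\le C\eta. \tag{5.9}
\end{align*}
By (4.5) and (4.8),
\begin{align*}
\Big|\frac{\mathrm d}{\mathrm d\tau}(e^{-\tau}\alpha_n)\Big|\le C\varepsilon e^{-\tau}(1+\tau)^3+C(\delta+ze^\tau)z.
\end{align*}
The integral of the right-hand side over $[\tau_1,\tau_2]$ is at most $(C\eta+o(1))z$. For small $\eta$, both inequalities in (5.8) are thus strict, and the claim follows by continuity.

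The assertions on $\alpha_n$ in (5.1) follow from (5.3) and (5.8). By (5.7), $E\le E(\tau_2)=o(1)$, so $F_n=o(1)$ by (4.4). The property (a) is a part of Lemma 4.1. Since $e^{-\gamma\tau}(X_n^*+E)$ is non-decreasing, (5.9) gives $X_n^*+E\le C\eta e^{\gamma(\tau-\tau_2)}$ on $[\tau_0,\tau_2]$. For small $\eta$, (b) follows from (4.7).

We turn to (5.2). By (4.6) and (5.7)--(5.9), for small $\eta$,
\begin{align*}
-\sigma_nS_n\ge\frac{c_0}4ze^\tau=\frac{c_0}4\eta e^{\tau-\tau_2},\qquad \tau_1\le\tau\le\tau_2.
\end{align*}
By (4.6) and (5.3), $|S_n|\le C_a\eta e^{\tau-\tau_2}$ for $\tau\le\tau_1$. Set $\theta=e^{-(1-1/a)(\tau_2-\tau_1)}=o(1)$. The left-hand side of (5.2) equals
\begin{align*}
-\frac{\sigma_n}a\int_{\tau_0}^{\tau_2}e^{(\tau_2-\tau)/a}S_n\dd\tau\ge\frac\eta{a-1}\Big(\frac{c_0}4(1-\theta)-C_a\theta\Big).
\end{align*}
This gives (5.2) for large $n$ and closes the induction.
\end{proof}

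\section{Non-convergence}

It remains to read the sign $\sigma_n$ from the velocity field, and to check the assumptions of Theorem 1.3 for Navier-Stokes flows.

\begin{proof}[Proof of Theorem 1.3]
We take $a$ from Lemma 5.1 and define $v_*$ and $\nu_N$ by (3.1). We restore the index $N$, take the representative of $\omega_N$ which is weakly continuous in time, and set
\begin{align*}
\beta_n^N(t)=\alpha\Big(\chi\big(A_n^{-1}\omega_N(\xi_n^N(t)+\ell_n\,\cdot\,,t)-W\big)\Big),\qquad 0\le t\le T_n.
\end{align*}
In the disk $B_5$ of the $n$-th frame, $A_n^{-1}\omega_N=\curl U_n=W_n+G_n+\curl f_n$. Hence $|\beta_n^N-\alpha_n|\le C(\delta+F_n)=o(1)$ on $[0,t_n^N]$.

Fix $n$ large. Let $N,N'>n$ have different parities, with $t_n^N\le t_n^{N'}$. Applying (5.1) for both indices at the time $t_n^N$, we obtain
\begin{align*}
\sup_{0\le t\le T_n}|\beta_n^N(t)-\beta_n^{N'}(t)|\ge\eta/4. \tag{6.1}
\end{align*}

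Suppose that a subsequence of $v_N$ converges in the sense of distributions, and hence weakly-star in $L^\infty$. The vector fields in (3.7) are uniformly bounded, uniformly Lipschitz in space, and converge weakly in time. So $\xi_n^N$ converges uniformly along this subsequence. By (1.2) and the Arzel\`a-Ascoli theorem, $\omega_N$ converges in $C([0,T_n];H^{-2}(B_\rho))$. Therefore $\beta_n^N$ converges uniformly on $[0,T_n]$. By (6.1), all but finitely many indices of the subsequence have the same parity.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
Let $u_0\in\mathcal X_q$ with $4\le q<\infty$. By \cite[Lemma 2.3 and Remarks 2.6 (iii)]{A2},
\begin{align*}
\|u_\nu(t)\|_{W^{1,q}(\Pi)}\le C_q\Big\|\frac{\omega_\nu^\theta(t)}r\Big\|_{L^q(\Pi)}\le C_q\Big\|\frac{\omega_0^\theta}r\Big\|_{L^q(\Pi)},\qquad t>0,\ \nu>0. \tag{6.2}
\end{align*}
In particular, $u_\nu$ is uniformly bounded. We use the planar coordinate $x=(z,r-1/2)$ in the disk $B=B_{1/4}$ and set $v_\nu=(u_\nu^z,u_\nu^r-\nu/r)$. Then
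\begin{align*}
\curl v_\nu=\omega_\nu^\theta,\qquad \D v_\nu=-\frac{u_\nu^r}r+\frac\nu{r^2}.
\end{align*}
The vorticity equation
\begin{align*}
\partial_t\omega^\theta+u^r\partial_r\omega^\theta+u^z\partial_z\omega^\theta-\frac{u^r}r\omega^\theta=\nu\Big(\partial_r^2+\partial_z^2+\frac1r\partial_r-\frac1{r^2}\Big)\omega^\theta
\end{align*}
is exactly $\partial_t\omega^\theta+\D(v_\nu\omega^\theta)=\nu\Delta_x\omega^\theta$. By (6.2), Theorem 1.3 applies to $v_{\nu_N}$ whenever
\begin{align*}
\omega_0^\theta-\curl v_*\quad\textrm{is bounded near}\ x=0. \tag{6.3}
\end{align*}

Let $v_*^{(k)}$ be the sum over $n\ge k$ in (3.1), with $k$ so large that its support lies in $B$. Define an axisymmetric field $u_*^{(k)}$ without swirl by $(u^z,u^r)=v_*^{(k)}/(2r)$. It is solenoidal in $\Pi$, and $u_*^{(k)}\to0$ in $\mathcal X_q$ as $k\to\infty$ for every $q<\infty$. It satisfies (6.3) because $v_*$ and $|x|\curl v_*$ are bounded. We take any one of these fields as $u_*$. Adding an element of $\mathcal X_\infty$ preserves (6.3). This proves (i).

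An arbitrary $u_0\in\mathcal X_q$ has the form $(u^z_0,u^r_0)=r^{-1}\nabla^\perp\psi$ in $B$, with $\psi\in W^{2,q}(B)$. We replace $\psi$ by $\psi+\varphi(\psi_\epsilon-\psi)$, where $\psi_\epsilon$ is a mollification and $\varphi\in C_c^\infty(B)$ equals one near the origin. This changes $u_0$ by an arbitrarily small amount in $\mathcal X_q$ and makes it smooth near $x=0$. Adding $u_*^{(k)}$ with large $k$, we obtain a nearby datum which satisfies (6.3). This proves (ii).

By (6.2), the equation (1.1) and the Arzel\`a-Ascoli theorem, every sequence $u_\nu$ with $\nu\to0$ has a subsequence which converges locally uniformly in $\overline\Pi\times[0,\infty)$. As in \cite[Theorem 1.2]{A2}, the limit is a weak solution of the Euler equations with the datum $u_0$, and it inherits the bound in $W^{1,q}$. We extract one such subsequence from the even indices $N$ and one from the odd indices. Under (6.3), the two limits differ in $\Pi\times(0,T)$ for every $T>0$ by Theorem 1.3. This proves (iii).
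\end{proof}

\begin{proof}[Proof of Theorem 1.2]
We may assume that $0\in G$. Take $\omega_*=\curl v_*^{(k)}$ with $k$ so large that the support lies in a small disk $B\subset G$. The vorticity solves the drift-diffusion equation, with the homogeneous Dirichlet condition if $G$ has a boundary. Its $L^1$- and $L^4$-norms do not increase, and the velocity is uniformly bounded by the Biot-Savart law. Thus Theorem 1.3 applies to every datum in $\omega_*+L^1\cap L^\infty$. This set does not depend on $k$. It is dense in $L^1\cap L^q$ because $\curl v_*^{(k)}\to0$ there as $k\to\infty$.
\end{proof}

\begin{rems}
\noindent (i) (Energy dissipation) In Theorem 1.1, the vorticity satisfies $\|\omega_\nu^\theta\|_2\le\|\omega_0^\theta/r\|_2$. The dissipation on $(0,T)$ is therefore $O(\nu)$. The limit fails to exist although there is neither anomalous dissipation nor a loss of local compactness.

\noindent (ii) (Perturbations depending on $\nu$) The terms $h_N$ and $k_N$ in Theorem 1.3 are arbitrary bounded sequences. In the settings of Theorems 1.1 and 1.2, convergence thus cannot be restored by corrections of the datum or by forces which depend on $\nu$, as long as their curls remain bounded and the local bounds on the solutions persist.

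\noindent (iii) (Dirichlet boundary condition) The Neumann condition was used only to obtain local bounds which are uniform in $\nu$. Such bounds are not known under the no-slip condition, and we make no assertion in that case.
\end{rems}

\begin{thebibliography}{99}

\bibitem{A1} K.~Abe. The Navier-Stokes equations with the Neumann boundary condition in an infinite cylinder. arXiv preprint, (2018).

\bibitem{A2} K.~Abe. Vanishing viscosity limits for axisymmetric flows with boundary. arXiv:1806.04811.

\bibitem{ACM} D.~Albritton, M.~Colombo, and G.~Mescolini. Non-unique vanishing viscosity solutions to the forced 2D Euler equations. arXiv:2507.19257.

\bibitem{Bardos} C.~Bardos. Existence et unicit\'e de la solution de l'\'equation d'Euler en dimension deux. {\em J. Math. Anal. Appl.}, 40:769--790, (1972).

\bibitem{BGS} C.~Bardos, Y.~Guo, and W.~Strauss. Stable and unstable ideal plane flows. {\em Chinese Ann. Math. Ser. B}, 23:149--164, (2002).

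\bibitem{BCK} E.~Bru\`e, M.~Colombo, and A.~Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. arXiv:2408.07934.

\bibitem{CFMS} \'A.~Castro, D.~Faraco, F.~Mengual, and M.~Solera. A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation. arXiv:2404.15995.

\bibitem{Choi} H.~Choi. Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653.

\bibitem{Coi} M.~P. Coiculescu. Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II. arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{CCS} M.~Colombo, G.~Crippa, and M.~Sorella. Anomalous dissipation and lack of selection in the Obukhov-Corrsin theory of scalar turbulence. {\em Ann. PDE}, 9, Paper No. 21, (2023).

\bibitem{DM} R.~J. DiPerna and A.~J. Majda. Concentrations in regularizations for 2-D incompressible flow. {\em Comm. Pure Appl. Math.}, 40:301--345, (1987).

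\bibitem{EN} K.-J. Engel and R.~Nagel. {\em One-parameter semigroups for linear evolution equations}. Springer-Verlag, New York, 2000.

\bibitem{Gal} L.~Galeati. The 2D Euler equations are well-posed for generic initial data in $L^2$. arXiv:2604.14100.

\bibitem{H1} T.~Y. Hou, X.~Qin, P.~Song, and W.~Zhang. A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations. arXiv:2610.40552.

\bibitem{H2} T.~Y. Hou, X.~Qin, P.~Song, and W.~Zhang. Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity. arXiv:2610.40553.

\bibitem{Kato} T.~Kato. {\em Perturbation theory for linear operators}. Springer-Verlag, Berlin, second edition, 1976.

\bibitem{Lorenz} E.~N. Lorenz. The predictability of a flow which possesses many scales of motion. {\em Tellus}, 21:289--307, (1969).

\bibitem{MY} T.~Miyakawa and M.~Yamada. Planar Navier-Stokes flows in a bounded domain with measures as initial vorticities. {\em Hiroshima Math. J.}, 22:401--420, (1992).

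\bibitem{Pal} S.~Palasek. Non-uniqueness in the Leray-Hopf class for a dyadic Navier-Stokes model. arXiv preprint, (2024).

\bibitem{Vishik} M.~Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II. arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{Yu} V.~I. Yudovich. Non-stationary flow of an ideal incompressible liquid. {\em Zh. Vychisl. Mat. i Mat. Fiz.}, 3:1032--1066, (1963).

\end{thebibliography}

\end{document}
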